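\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\C}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\Floc}{\mathcal F_{\mathrm{loc}}}
\newcommand{\dpath}{d_{\mathrm{path}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
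\newcommand{\wt}{\widetilde}

\begin{document}

\title[Brownian motion on simple CLE carpets]{Existence of a conformally covariant Brownian motion on simple conformal loop ensemble carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Brownian motion on the carpet of the conformal loop ensemble $\CLE_\kappa$ for every $\kappa\in(8/3,4]$. It is symmetric with respect to the volume measure of Miller and Schoug. Its Dirichlet form is determined by the loops, is conformally covariant, and is compatible with the Markov property of $\CLE$. The main step is to prove that the discrete extremal length of the carpet is tight and non-degenerate under a regularly varying normalization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $\kappa\in(8/3,4]$, the \emph{conformal loop ensemble} $\CLE_\kappa$ in a simply connected domain $D\subsetneq\C$ is a conformally invariant random collection $\Gamma$ of disjoint simple loops \cite{Sh,SW}. Its \emph{carpet} $\Upsilon$ is what remains of $D$ when the open regions bounded by the loops are removed. For $\kappa=3$ it describes the scaling limit of a critical Ising spin cluster \cite{BH}. The carpet has dimension \cite{SSW,NW}
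\[ d=1+\frac2\kappa+\frac{3\kappa}{32}<2, \]
and Miller and Schoug \cite{MS} showed that it carries a canonical volume measure $\Xi$, conformally covariant with exponent $d$.

A symmetric diffusion is specified by a measure and an energy. In this paper we construct an energy with the same kind of covariance and locality as $\Xi$, and hence a Brownian motion on $\Upsilon$. For $U\subseteq D$ open and simply connected, let $U^\Gamma$ be $U$ minus the closure of the union of the filled loops which meet $D\setminus U$. Recall that the loops $\Gamma_V$ in a component $V$ of $U^\Gamma$ form a $\CLE_\kappa$ in $V$.

\begin{defin}\label{def:energy}
Consider a rule which assigns to $(D,\Upsilon)$ a vector space $\Floc\subseteq C(\Upsilon)$ and Radon measures $\mu_f$ on $\Upsilon$ which depend quadratically on $f\in\Floc$. We call it a \emph{$\CLE_\kappa$ energy with exponent $\alpha$} if the following hold a.s.\ in each $D$.
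\begin{enumerate}[(i)]
\item The form $\CE(f)=\mu_f(D)$, defined for compactly supported $f\in\Floc$, is closable in $L^2(\Xi)$. Its closure $(\CE,\CF)$ is a regular, strongly local, irreducible Dirichlet form on $\Upsilon$. The elements of $\CF$ are continuous and every point has positive capacity.
\item If $\varphi\colon D\to\wt D$ is conformal, then $f\mapsto\wt f=f\circ\varphi^{-1}$ maps $\Floc$ onto the space assigned to $(\wt D,\varphi(\Upsilon))$, and
\[ \mu_{\wt f}(\varphi(A))=\int_A|\varphi'(z)|^{-\alpha}\,d\mu_f(z)\quad\text{for all Borel }A\subseteq D. \]
\item If $V$ is a component of $U^\Gamma$, then the spaces assigned to $\Gamma$ and to $\Gamma_V$ contain the same functions with compact support in $V$, and these have the same energy measures.
\end{enumerate}
\end{defin}

By (i) and \cite{FOT}, there is a $\Xi$-symmetric diffusion on $\Upsilon$ which can be started from every point and runs until it reaches $\partial D$. We call it the Brownian motion of the energy. By (iii), killing it upon leaving $V$ gives the Brownian motion of $\Gamma_V$. By (ii), scaling space by $r$ scales time by $r^{d+\alpha}$.

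Let $\dpath(x,y)$ be the infimum of the diameters of the paths in $\Upsilon$ from $x$ to $y$. Let $R(x,y)=\sup\{|f(x)-f(y)|^2:f\in\CF,\ \CE(f)\le1\}$ be the effective resistance, and let $T(x,r)$ be the mean exit time from $B(x,r)$ of the diffusion started at $x$.

\begin{thm}\label{thm:main}
For each $\kappa\in(8/3,4]$ there exists a $\CLE_\kappa$ energy, with an exponent $\alpha=\alpha(\kappa)\ge2-d$. Almost surely, locally uniformly in $x\in\Upsilon$,
\[ R(x,y)=\dpath(x,y)^{\alpha+o(1)}\ \text{ as }y\to x,\qquad T(x,r)=r^{d+\alpha+o(1)}\ \text{ as }r\to0. \]
\end{thm}

The exponent is the growth rate of a discrete resistance. Write $K^\eps$ for the closed $\eps$-neighborhood of $K$ and $\|\cdot\|$ for the norm of $L^2(\C)$. For $\rho\ge0$ and a family $\CA$ of compact sets, put
\begin{equation}\label{eq:lambda}
\ell_\eps^\rho(K)=\frac1\eps\int_{K^\eps}\rho(z)\,dz,\qquad \lambda_\eps(\CA)=\sup_{\|\rho\|\le1}\ \inf_{K\in\CA}\ell^\rho_\eps(K).
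\end{equation}
Thus $\lambda_\eps(\CA)^2$ is the extremal length of $\CA$ at resolution $\eps$. It is infinite if $\CA$ is empty.

\begin{thm}\label{thm:tight}
Fix $\kappa\in(8/3,4]$. There are $\alpha\ge2-d$ and a deterministic function $b$, with $b(t\eps)/b(\eps)\to t^{-\alpha/2}$ as $\eps\to0$ for each $t>0$, such that the following holds. Let $D=\D$, let $\ol{B(z,2r)}\subseteq\D$, and let $\CA$ be the family of paths in $\Upsilon$ from $B(z,r)$ to $\partial B(z,2r)$. Conditionally on $\CA\ne\emptyset$, the variables $\lambda_\eps(\CA)/b(\eps)$, $\eps\in(0,1)$, are tight in $(0,\infty)$.
\end{thm}

\begin{rmk}
The exponents in the two theorems are the same, and Theorem~\ref{thm:tight} determines $\alpha$ without any choices. The energy is built using two deterministic averages over scales. We do not prove that it is unique up to a constant, nor that random walks on lattice clusters converge to its diffusion.
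\end{rmk}

\subsection*{Related work}
For $\kappa\in(4,8)$, Miller and Yuan \cite{MY1} constructed and characterized the Brownian motion on the $\CLE_\kappa$ gasket. For $\kappa=6$ it is the scaling limit of random walk on critical percolation \cite{DMMY}. The gasket can be cut into pieces at finitely many points, and the carpet cannot. To our knowledge, no such diffusion had been constructed for any $\kappa\in(8/3,4]$. What is known for the carpet concerns its geodesic metric, for $\kappa<4$ \cite{Mi,MT}, and its measure, which is a multiple of the Minkowski content \cite{MY2}. On the deterministic Sierpi\'nski carpet, Brownian motion was constructed in \cite{BB,KZ} and shown to be unique in \cite{BBKT}.

We borrow several ideas. Formula \eqref{eq:lambda} is a variant of the combinatorial modulus \cite{Ca}, which is used to build energies in \cite{Ki2}; neighborhoods of paths are used in \cite{Mi}. Conformal maps were used to turn easy crossings into hard ones in \cite{DF,DDDF}. The count of pivotal squares in Section~\ref{sec:nondeg} is inspired by Tim\'ar's proof of cluster repulsion \cite{Ti}. Comparisons through good scales appear in \cite{GM,DG}. Our approximate energies are of Korevaar--Schoen type \cite{KS}, and averaging over scales to gain self-similarity goes back to \cite{KZ}.

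\subsection*{Outline}
Section~\ref{sec:prel} collects facts about the loop-soup and extremal length. In Section~\ref{sec:upper} we normalize by a high moment, which gives a modulus of continuity along a sequence of scales. Section~\ref{sec:nondeg} is the heart of the paper. It shows that if some crossing has negligible resistance along this sequence, then all crossings do, which the normalization forbids. Section~\ref{sec:exp} passes to all scales and proves Theorem~\ref{thm:tight}. Section~\ref{sec:form} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prel}

For a ball $B$, we write $tB$ for the concentric ball with $t$ times the radius. Squares are dyadic. A square $S$ of level $j$ has side $2^{-j}$, and $B_S$ is the concentric open ball of radius $2^{-j}$. Squares are closed, except that we use the half-open partition when we speak of the squares containing a point. Constants may depend on $\kappa$.

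\subsection{The loop-soup and free paths}
Let $\omega$ be a Brownian loop-soup \cite{LW} in a bounded simply connected domain $D$, with the intensity corresponding to $\kappa$. It is a conformally invariant Poisson process, so it satisfies Harris' inequality. The loops $\omega_U$ contained in $U$ form a soup in $U$. The loops of diameter greater than $\delta$ have finite intensity, so the collection $\omega^\delta$ of the other loops has the law of $\omega$ conditioned on an event of positive probability. A fixed point is a.s.\ surrounded by arbitrarily small loops.

We use two results of \cite{SW}.
\begin{enumerate}
\item[(S1)] The filled closures $J_i$ of the outermost clusters are disjoint closed Jordan disks in $D$, and their boundaries form a $\CLE_\kappa$. If $D$ is a round disk, then $\diam J_i\to0$.
\item[(S2)] Let $U\subseteq D$ be simply connected, and remove from it the closure of the union of the clusters which meet $D\setminus U$. Given what is removed, the loops in each remaining component $V$ form a soup in $V$, and $V$ is simply connected.
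\end{enumerate}
Put $\Upsilon^\circ=D\setminus\bigcup_iJ_i$. A \emph{chain} is a path contained in finitely many loops of $\omega$.

\begin{lem}\label{lem:small}
Almost surely, the largest diameter of a cluster of $\omega^\delta$ tends to $0$ with $\delta$. In particular, $\diam J_i\to0$ in every bounded $D$.
\end{lem}
\begin{proof}
Embed $D$ in a much larger disk. If the claim fails, then there is $R>0$ with the following property. For each $r$, some ball of radius $r$ has positive probability of meeting, for every $\delta$, a chain of $\omega^\delta$ of diameter $R$. This is a tail event, and away from the boundary its probability does not depend on the center. So a.s.\ every ball in the middle of the disk meets a cluster of diameter at least $R$. By (S1), this is false near a point of $\Upsilon^\circ$.
\end{proof}

The complement of a family of disjoint closed Jordan disks with diameters tending to $0$ has the following standard properties; see \cite{Wh}.
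\begin{enumerate}
\item[(T1)] If $\sigma$ is a path in $D$ with endpoints in $\Upsilon^\circ$, then each neighborhood of the compact set $\sigma\cup\bigcup\{J_i:J_i\cap\sigma\neq\emptyset\}$ contains a path in $\Upsilon^\circ$ with the same endpoints. Each point of $\Upsilon^\circ$ is surrounded by arbitrarily small Jordan curves in $\Upsilon^\circ$.
\item[(T2)] Each path in $\Upsilon$ is a uniform limit of paths in $\Upsilon^\circ$.
\item[(T3)] For each $\eta>0$ there is $\eta'>0$ such that two points of $\Upsilon$ (resp.\ $\Upsilon^\circ$) joined by a path in $D$ of diameter at most $\eta'$ are joined by a path in $\Upsilon$ (resp.\ $\Upsilon^\circ$) of diameter at most $\eta$.
\end{enumerate}
For (T1), Moore's theorem collapses the disks to countably many points, which paths can avoid. For (T2) and (T3), one first moves off, or around, the finitely many large disks.

Call $x$ \emph{free} if for each $r>0$ there is $r'>0$ such that no chain joins $B(x,r')$ to $\partial B(x,r)$. Let $Z=Z(\omega)$ be the set of free points, and call a path free if it lies in $Z$. The set $Z$ is decreasing in $\omega$. For $O$ open, $Z\cap O$ depends only on the parts of the loops in $O$. Moreover, $Z$ contains $\Upsilon^\circ$ and misses every loop of $\omega$ and every $\partial J_i$. Hence
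\begin{equation}\label{eq:dich}
\text{a free path lies either in $\Upsilon^\circ$ or in the interior of one $J_i$.}
\end{equation}

\begin{lem}\label{lem:free}
Almost surely the following hold.
\begin{enumerate}[(a)]
\item If $B\Subset B'\Subset B''\Subset D$ are concentric balls, then only finitely many path components of $Z\cap B''$ contain a crossing of $B'\setminus B$.
\item Let $x$ lie on a non-constant free path. Then $x$ is surrounded by arbitrarily small free Jordan curves. For each $\eta>0$ there is $\eta'>0$ such that every point of $B(x,\eta')$ which lies on a free path of diameter at least $\eta$ is joined to $x$ by a free path of diameter at most $\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\delta$ so that the clusters of $\omega^\delta$ are much smaller than the paths in question. By \eqref{eq:dich}, these paths lie in $\Upsilon^\circ(\omega^\delta)$. A point of $\Upsilon^\circ(\omega^\delta)$ is free for $\omega$ if it avoids the finitely many loops of $\omega\setminus\omega^\delta$. So (b) follows from (T1) and (T3) for $\omega^\delta$.

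For (a), the loops of $\omega\setminus\omega^\delta$ have a finite number $k$ of maximal arcs in the annulus which reach its middle half. Given $k+2$ disjoint free crossings, one of the sectors between consecutive crossings contains none of these arcs. Join its two sides by an arc of the middle circle and apply (T1) for $\omega^\delta$. This joins two of the crossings by a free path in $B''$.
\end{proof}

The same argument shows that being joined by a free path in an open set is a Borel relation, since it is witnessed by a value of $\delta$ and a polygonal path. The value of $\lambda_\eps$ depends only on which polygonal open sets contain a member of the family. The quantities below are therefore universally measurable.

\subsection{Decoupling}
Let $M$ be a large constant, fixed by the next lemma. A variable is \emph{local} to a ball $B$ if it is a function of $Z\cap10B$. Its \emph{reference law} is its law for the soup in $10M^2B$, and $\E_0$ denotes the corresponding expectation. The ball $B$ is \emph{active} if a free path joins $10B$ to $\partial(10MB)$. We apply these words to a square $S$ through $B_S$.

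\begin{lem}\label{lem:dom}
There are $M,C$ such that the following holds. If the closures of $10MB_1,\dots,10MB_k$ are disjoint and contained in $D$, and $F_i\ge0$ is local to $B_i$, then
\[ \E\Big[\prod_iF_i\one_{\{B_i\text{ active}\}}\Big]\le\prod_iC\,\E_0[F_i]. \]
\end{lem}
\begin{proof}
Scale so that $10B=\D$. The loops not contained in $M\D$ make a finite number $N$ of excursions in $M\D$ which hit $\ol\D$. Condition on these loops with those excursions erased and their endpoints retained. This determines $Z\setminus M\ol\D$, so it suffices to bound the conditional expectation of one factor.

By the Markov property of the loop measure \cite{LW,LJ}, the excursions are conditionally independent Brownian excursions with given endpoints, conditioned to hit $\ol\D$, and they are independent of $\omega_{M\D}$. Call the part of an excursion between its first and last visits to $\ol\D$ its core. The Poisson kernel between the two boundary circles of $M\D\setminus\ol\D$ is constant up to a factor tending to $1$ as $M\to\infty$. So the law of each core is within a factor $2$ of a law $Q$ which does not depend on the endpoints. The set $Z\cap\D$ is a function of $\omega_{M\D}$ and the cores. Let $I_k$ be the expectation of $F$ when there are $k$ independent cores of law $Q$.

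Given the cores, the initial parts of the excursions are independent. Each has a uniformly positive conditional chance of closing a loop around $\D$ in each dyadic annulus it crosses. So it fails to disconnect the two circles with probability at most $\eta_M$, where $\eta_M\to0$. If $B$ is active then all of them fail. For large $M$, the conditional expectation is thus at most $(2\eta_M)^NI_N\le16^{-N}I_N$.

On the other hand, $\E_0[F]\ge\sum_k\p_0[N=k]2^{-k}I_k$. For $k\geq 1$, the intensity of the loops in $M^2\D$ with exactly $k$ such excursions is a constant times $k^{-1}\operatorname{tr}(P^k)$. Here $P$ is the kernel on $\partial\D$ of a Brownian motion which travels to $\partial(M\D)$ and returns before leaving $M^2\D$. It has mass $1/2$, and its density with respect to the uniform law is at least $1/4$ for large $M$. Hence $\p_0[N=k]\ge c8^{-k}$ and $16^{-k}I_k\le C\,\E_0[F]$ for every $k\ge0$.
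\end{proof}

Put $L=1000M$, $S^+=6LB_S$ and $\theta=(2-d)/8$. The \emph{ring} $\CR_i(x)$ consists of the level $i$ squares whose centers are at distance between $L2^{-i}$ and $3L2^{-i}$ from the center of the level $i$ square containing $x$. The rings of levels $j,\dots,i$ cover $\{z:1.2L2^{-i}\le|z-x|\le2.8L2^{-j}\}$.

\begin{lem}\label{lem:good}
Let $\vartheta\in(0,1)$ and $q\ge50/(\theta\vartheta)$. There is $K_0$ such that the following holds. Let $A\subseteq D$ be compact, and for each square let $W_S\ge0$ be local with $\E_0[W_S^q]\le1$. With probability at least $1-C2^{-n}$, where $C$ does not depend on $(W_S)$, for every $x\in A$ all but $\vartheta n$ of the levels $1\le j\le n$ satisfy
\begin{equation}\label{eq:good}
W_S\le K_02^{\theta(i-j)/2}\quad\text{for all }i\ge j\text{ and all active }S\in\CR_i(x).
\end{equation}
Also, for each $t\ge0$ there is $p=p(t,\vartheta)>0$ such that, if $E_S$ are local events with $\p_0[E_S]\ge1-p$, then the same conclusion holds with \eqref{eq:good} replaced by: $E_S$ occurs for all active $S\in\CR_j(x)\cup\dots\cup\CR_{j+t}(x)$.
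\end{lem}
We always include among the exceptional levels those below a fixed $i_0$ with $20L2^{-i_0}<1\wedge\dist(A,\partial D)$.
\begin{proof}
Let $t_S$ be the least integer $t\ge0$ with $W_S\le K_02^{\theta t/2}$, and put $\Lambda=20/\vartheta$. By Markov's inequality, $\E_0[2^{\Lambda t_S}-1]\le CK_0^{-q}$. Let $t_i(x)$ be the maximum of $t_S$ over the active $S\in\CR_i(x)$, or $0$ if there are none. Then
\[ 2^{\Lambda t_i(x)}\le1+\sum_{S\in\CR_i(x)}(2^{\Lambda t_S}-1)\one_{\{S\text{ active}\}}. \]
Squares from distinct rings of the same parity satisfy the hypothesis of Lemma~\ref{lem:dom}. Expanding the product gives $\E[2^{\Lambda\sum t_i(x)}]\le2^n$ for large $K_0$, where the sum is over $i\in[i_0,n]$ of one parity. These rings depend only on the level $n$ square containing $x$. By a union bound, with probability at least $1-C2^{-n}$,
\[ \sum_{i_0\le i\le n'}t_i(x)\le8n'/\Lambda=0.4\,\vartheta n'\quad\text{for all }n'\ge n\text{ and }x\in A. \]
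If $j\in[i_0,n]$ violates \eqref{eq:good}, then $i-t_i(x)<j\le i$ for some $i$, and necessarily $i\le2n$. There are at most $0.8\,\vartheta n$ such $j$. For the last assertion take $W_S=p^{-1/q}\one_{E_S^c}$.
\end{proof}

\subsection{Discrete extremal length}
The function $\ell^\rho_\eps$ is monotone, subadditive, and upper semicontinuous for the Hausdorff distance. It satisfies $\ell^\rho_\eps(K)\le C(1+\diam(K)/\eps)\|\rho\|$. The quantity $\lambda_\eps$ is unchanged when the sets and $\eps$ are scaled together, and it has the following properties.
\begin{enumerate}
\item[(E1)] If every union $K_1\cup\dots\cup K_k$ with $K_i\in\CA_i$ contains a member of $\CA$, then $\lambda_\eps(\CA)\le\sum_i\lambda_\eps(\CA_i)$.
\item[(E2)] $\min_i\lambda_\eps(\CA_i)\le k\,\lambda_\eps(\CA_1\cup\dots\cup\CA_k)$.
\item[(E3)] If $\varphi$ is $\Lambda$-bi-Lipschitz on a set $A$ containing the members of $\CA$, and $\Lambda^{-1}\le\eps/\eps'\le\Lambda$, then $\lambda_\eps(\varphi\CA)\le C(\Lambda)\lambda_{\eps'}(\CA)$.
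\end{enumerate}
The first is immediate, and the second follows by averaging nearly optimal weights. For the third, tile the plane by cells of side $\eps'/2$ and pick a point $z\in A$ in each cell meeting $A$. Given $\rho$, let $\rho'$ equal $4(\eps\eps')^{-1}\int_{B(\varphi(z),\Lambda\eps'+\eps)}\rho$ on that cell. Then $\ell^{\rho'}_{\eps'}(K)\ge\ell^\rho_\eps(\varphi K)$ and $\|\rho'\|\le C\|\rho\|$.

We attach two local variables to a ball $B$. Let $X_\eps(B)$ be the value of $\lambda_\eps$ on the free crossings of $2\ol B\setminus B$. Call a path $\gamma$ in $\C$ \emph{admissible} for $B$ if $\gamma\cap2B\subseteq Z$. A \emph{bypass} of $\gamma$ is a compact set $F\subseteq Z\cap2B$ such that $F\cup(\gamma\setminus B)$ contains a path with the same endpoints as $\gamma$. Put
\[ Y_\eps(B)=\sup_{\gamma\text{ admissible}}\lambda_\eps(\{\text{bypasses of }\gamma\}). \]
Since $\gamma\cap\ol B$ is a bypass, $Y_\eps(B)\le C(1+\diam(B)/\eps)$.

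\begin{lem}\label{lem:chain}
Let $\gamma$ be admissible for $B_1,\dots,B_k$, and let $\rho\geq 0$ and $\delta>0$ be given. There is a compact $F\subseteq Z\cap\bigcup_i2B_i$ such that $F\cup(\gamma\setminus\bigcup_iB_i)$ contains a path with the same endpoints as $\gamma$, and
\[ \ell^\rho_\eps(F)\le\delta+\sum_iY_\eps(B_i)\,\|\rho\one_{(2B_i)^\eps}\|. \]
\end{lem}
\begin{proof}
Replace the current path by one which uses a nearly shortest bypass in $B_1$, then in $B_2$, and so on. The path remains admissible. Let $F$ be the union of the bypasses.
\end{proof}

Lower bounds are expressed by weights. Suppose that $\eps\le2^{-j}$ and that $X_\eps(B_S)\ge v$ for all active $S\in\CR_j(x)$. Summing nearly optimal weights for these squares gives a weight $\rho$, supported in $B(x,4L2^{-j})$, with $\|\rho\|\le C/v$ and
\begin{equation}\label{eq:barrier}
\ell^\rho_\eps(\gamma)\ge1\quad\text{for each free path $\gamma$ from }B(x,2^{1-j})\text{ to }\partial B(x,4L2^{-j}).
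\end{equation}
By (T2), the inequality also holds for paths in $\Upsilon$. We call such a weight a \emph{barrier} at $(x,j)$. The next lemma combines barriers of different sizes.

\begin{lem}\label{lem:layer}
Let $\CS$ be a finite set of squares of levels in $[1,m]$. For $S\in\CS$ let $e_S\ge0$, and let $\rho_S\ge0$ be supported in $S^+$. Then $\rho=k^{-1}\sum_Se_S\rho_S$ satisfies
\[ \|\rho\|^2\le Cmk^{-2}\sum_Se_S^2\|\rho_S\|^2. \]
Suppose that each point of $\gamma$ is contained in at least $k$ squares of $\CS$, and that $\ell^{\rho_S}_\eps(\gamma)\ge1$ whenever $S$ meets $\gamma$. Then $\ell^\rho_\eps(\gamma)\ge\sum_{S\in\CS'}e_S$ for some $\CS'\subseteq\CS$ which covers $\gamma$.
\end{lem}
\begin{proof}
The balls $S^+$ of one level have bounded overlap, which gives the first claim. For $0\le l<k$, the squares of $\CS$ which meet $\gamma$ and have exactly $l$ strict ancestors in $\CS$ cover $\gamma$. These $k$ covers are disjoint. Take the one with the smallest sum.
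\end{proof}

\section{Upper bounds at record scales}\label{sec:upper}

A subscript $n$ will stand for $\eps=2^{-n}$. Let $C_*\ge2$ be the constant in (E3) for $\Lambda=2$. Fix
\[ \vartheta=\min\Big(\frac1{100},\frac{\theta}{10\log_2C_*}\Big),\qquad q\ge\frac{50}{\theta\vartheta},\qquad a_n=1+\E_0[Y_n(\D)^q]^{1/q}. \]
Then $C_*^{-1}\le a_{n+1}/a_n\le C_*$. If $S$ has level $j\le n$, the reference $L^q$ norm of $Y_n(B_S)$ is at most $a_{n-j}$.

\begin{lem}\label{lem:growth}
We have $\liminf_nn^{-1}\log_2a_n\ge4\theta=(2-d)/2$.
\end{lem}
\begin{proof}
With positive probability, $\Upsilon^\circ\cap\D$ contains a path whose endpoints are at distance at least $c>0$. By \eqref{eq:dich}, each of its bypasses contains a path in $\Upsilon^\circ$ with these endpoints. So each has length at least $c'$ for $\rho=\one_{\Upsilon^\eps\cap3\D}$. By \cite{SSW}, $\p[\dist(z,\Upsilon)\le\eps]\le\eps^{2-d+o(1)}$ locally uniformly. Hence $\|\rho\|^2\le\eps^{2-d+o(1)}$ with probability tending to $1$.
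\end{proof}

Call $n$ a \emph{record} if $a_{n-j}\le2^{-\theta j}a_n$ for all $0\le j\le n$. There are infinitely many records by Lemma~\ref{lem:growth}. Fix a compact $A\subseteq D$. If $n$ is a record and $j\le n$ is large enough in terms of $A$ and $D$, Lemma~\ref{lem:dom} gives
\begin{equation}\label{eq:max}
\Big\|\max_SY_n(B_S)\Big\|_{L^q}\le C2^{2j/q}a_{n-j}\le C2^{-\theta j/2}a_n,
\end{equation}
where the maximum is over the active level $j$ squares meeting $A$.

Let $w_n(\eta)$ be the supremum, over free paths $\gamma\subseteq A$ of diameter at most $\eta$, of the value of $\lambda_n$ on the free paths in $\gamma^\eta$ with the same endpoints as $\gamma$.

\begin{lem}\label{lem:modulus}
For records $n$ and small $\eta$, we have $\|w_n(\eta)\|_{L^q}\le C(1+\eta^{\theta/2}a_n)$.
\end{lem}
\begin{proof}
If $\diam\gamma\le200M2^{-n}$, use $\gamma$ itself. Otherwise choose $j\le n$ with $100M2^{-j}<\diam\gamma\le200M2^{-j}$. The level $j$ squares meeting $\gamma$ are active, and their number is bounded. Apply Lemma~\ref{lem:chain} and sum \eqref{eq:max} over $j$.
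\end{proof}

We next check that the moment defining $a_n$ is not carried by rare events.

\begin{lem}\label{lem:nonzero}
There is no infinite sequence of records along which $Y_n(\D)/a_n\to0$ in probability under the reference law.
\end{lem}
\begin{proof}
Suppose that there is one. Fix a small $\eta$, and levels $j,k$ with $100M2^{-j}\le\eta$ and $100M2^{-k}\le2^{-j}$. Consider only squares which meet $\ol\D$. Let $Y'$ be the largest value of $Y_n$ on an active level $j$ square. Let $Y''$ be the maximum of $Y_n(B_S)\wedge Y_n(B_{S'})$ over active level $k$ squares $S,S'$ whose centers are more than $20M2^{-k}$ apart.

Let $\gamma$ be admissible for $\D$. If $\diam\gamma\le\eta$, its contribution to $Y_n(\D)$ is at most $w_n(\eta)$. Otherwise, all squares of levels $j$ and $k$ which it meets are active. Every active level $k$ square has $Y_n\le Y''$, except those near the maximizing one, and four level $j$ squares cover these exceptions. Lemma~\ref{lem:chain} gives
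\[ Y_n(\D)\le w_n(\eta)+4Y'+C_kY''. \]
By Lemma~\ref{lem:dom} and (E3), $\p[Y''>ta_n]\le C_k\p_0[C_kY_n(\D)>ta_n]^2$. The variables $Y_n(\D)/a_n$ are bounded in $L^q$ and tend to $0$ in probability, so integrating against $t^{q-1}dt$ gives $\|Y''\|_{L^q}=o(a_n)$. By \eqref{eq:max} and Lemma~\ref{lem:modulus}, $a_n\le C\eta^{\theta/2}a_n+o(a_n)$. This is false for small $\eta$.
\end{proof}

\section{Non-degeneracy}\label{sec:nondeg}

In this section we prove the following.

\begin{prop}\label{prop:nondeg}
Under the reference law, $a_n/X_n(\D)$ is tight as $n$ ranges over the records.
\end{prop}

We assume throughout the section that this fails, and will contradict Lemma~\ref{lem:nonzero}.

\subsection{Null families}
There is a sequence of records along which $\p_0[X_n(\D)\le s_na_n]$ is bounded below, for some $s_n\to0$. Fix a free ultrafilter on it. For a family $\CA$ depending on a soup $\omega$, let $\lambda(\CA)\in[0,\infty]$ be the limit in law of $\lambda_n(\CA)/a_n$ along the ultrafilter. We take the limit jointly with $\omega$, with all the countably many families under consideration, and with the variables $w_n(\eta)/a_n$ for dyadic $\eta$. The limits $w(\eta)$ of the latter tend to $0$ a.s.\ as $\eta\to0$, by Lemma~\ref{lem:modulus}.

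Call $\CA$ \emph{null} if $\lambda(\CA)=0$. By assumption, the free crossings of $2\ol\D\setminus\D$ are null with positive probability. The law of $\omega$ does not depend on $n$, so inequalities whose coefficients are functions of $\omega$ pass to the limit. So do independence and positive association. This gives the following rules.
\begin{enumerate}
\item[(N1)] In the situation of (E1), if all the $\CA_i$ are null then so is $\CA$. If a finite union of families is null, then one of them is null.
\item[(N2)] A conformal map, possibly depending on $\omega$, preserves nullity of families contained in a compact subset of its domain.
\item[(N3)] Let $\CA$ be null. Suppose that for each $K\in\CA$ there are at most $k$ free paths $\sigma_i\subseteq A$ of diameter at most $\eta$ such that $K\cup\bigcup_i\sigma_i'$ contains a member of $\CA'$ whenever each $\sigma_i'$ is a free path in $\sigma_i^\eta$ with the endpoints of $\sigma_i$. Then $\lambda(\CA')\le kw(\eta)$.
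\item[(N4)] Families depending on disjoint parts of the soup give independent variables. For families which are decreasing in $\omega$, the variables $\lambda(\CA)$ and the increasing functions of $\omega$ are together positively associated.
\end{enumerate}

For the soup in $10\D$, let $\CC(W)$ be the family of free Jordan curves in $4\D$ which have $W$ in their interior.

\begin{lem}\label{lem:circuit}
With positive probability, $\CC(2\ol\D)$ is null.
\end{lem}
\begin{proof}
Each crossing of $2\ol\D\setminus\D$ has a subpath whose endpoints $u,v$ realize its diameter. This subpath lies in the rectangle of width $|u-v|$ and height $2|u-v|$ which has $u$ and $v$ as midpoints of opposite sides. Sort the crossings by the positions of $u,v$ up to an error $\delta$, and use (N1). We obtain a deterministic open rectangle $Q$, with sides of order $1$, and a compact subset of $Q$ such that with positive probability the free paths in this subset which join the $C\delta$-neighborhoods of two opposite midpoints are null. These paths are also free for $\omega_Q$.

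Map $Q$ conformally onto any given rectangle $Q'$, respecting the axes of symmetry. If $\delta$ is small, (N2) gives the same conclusion for $\omega_{Q'}$ and prescribed neighborhoods of the midpoints of the short sides of $Q'$. Now take four thin rectangles in $4\D\setminus2\ol\D$ which cross each other to form a frame around $2\ol\D$. By (N4), with positive probability all four families are null and no loop leaving one of the rectangles comes near its compact subset. The paths are then free for $\omega$, and (N1) applies.
\end{proof}

\subsection{Linked points}
Consider the soup in $\D$, and points $x,y\in t\D$ with $t<1$. Consider closed paths in $\C\setminus\{x,y\}$ with different winding numbers about $x$ and $y$, which consist of a path $\gamma_1$ with $\gamma_1\cap t\ol\D\subseteq\Upsilon^\circ$ followed by a path $\gamma_2$ of diameter at most $\eta$. Let $\CG(x,y;t,\eta)$ be the family of the resulting sets $\gamma_1\cap t\ol\D$. It is decreasing in $\omega$.

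We say that $x$ and $y$ are \emph{linked} if $\CG(x,y;t,0)$ is not null for some $t$, and hence for all larger $t$. A conformal map restricted to a closed subdisk of $\D$ extends to a homeomorphism of $\C$, so these families can be transported by conformal maps. By (N2), the probability that $x$ and $y$ are linked is a function $\tau(r)$ of their hyperbolic distance $r$. We use curvature $-1$, so a circle of radius $r\geq 1$ has length of order $e^r$.

\begin{lem}\label{lem:gap}
Almost surely, if $x$ and $y$ are linked, then $\CG(x,y;t,\eta)$ is not null for all $t$ close to $1$ and all small $\eta>0$.
\end{lem}
\begin{proof}
Let $t_0<t$ and suppose that $\CG(x,y;t,\eta)$ is null for every $\eta>0$. If $\gamma_2$ misses $t_0\ol\D$, the closed path already gives a member of $\CG(x,y;t_0,0)$. Otherwise, for small $\eta$, the endpoints of $\gamma_2$ lie in $\Upsilon^\circ$, and (T3) replaces $\gamma_2$ by a short path in $\Upsilon^\circ$. The winding numbers do not change, because $x$ and $y$ are a.s.\ at positive distance from $\Upsilon$. By (N3), $\CG(x,y;t_0,0)$ is null.
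\end{proof}

\begin{prop}\label{prop:tau}
For $r\ge2$ we have $\tau(r)\le2e^{1-r}$.
\end{prop}

The idea is as follows. Inside the outermost null circuit there is an independent soup. If $\tau(r)$ were larger, a sequence of $l$ links would reach exponentially many places at which one extra loop destroys all null circuits. Ordering such loops shows that there can be only polynomially many.

\begin{proof}
\emph{Step 1. Pivotal squares.} Work with the soup in $10\D$ and put $\CC=\CC(\ol\D)$. Consider squares $S\subseteq5\D$ of side $s\le10^{-3}$. Let $\CM_S$ be the set of loops which surround $10\ol B_S$, have diameter in $[100s,200s)$, and have the center of their bounding box in the half-open square $S$. These sets are disjoint, and the loops of $\CM_S$ lie in $300B_S$. The probability $p_*>0$ that $\omega$ meets $\CM_S$ does not depend on $S$.

Let $\CC^S$ be the family $\CC$ for the configuration $\omega\setminus\CM_S$. We say that
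\begin{itemize}
\item $S$ is \emph{pivotal} if $\CC^S$ is null and $\CC$ is not;
\item $S'\ne S$ \emph{precedes} $S$ if the curves of $\CC^{S'}$ with $10\ol B_S$ in their exterior are null;
\item $S$ is \emph{$k$-open} if $\CC$ is null, the curves of $\CC$ which avoid $10\ol B_S$ are not null, and at most $k$ squares precede $S$.
\end{itemize}
We claim that
\begin{equation}\label{eq:open}
\E[\#\{k\text{-open squares}\}]\le(2k+1)/p_*.
\end{equation}

Let $S\neq S'$ be pivotal. The union $H_S$ of the filled loops of $\omega\cap\CM_S$ is connected and contains $10\ol B_S$, and every curve of $\CC^{S'}$ avoids it. Suppose that neither square precedes the other. By (N1), the curves of $\CC^{S'}$ surrounding $H_S$ are null, and so are the curves of $\CC^S$ surrounding $H_{S'}$. The outer boundary of the union of two such curves is a Jordan curve which avoids $H_S\cup H_{S'}$, so it belongs to $\CC$. Then $\CC$ is null, a contradiction. Thus, of any two pivotal squares, one precedes the other. It follows that at most $2k+1$ pivotal squares have $k$ or fewer predecessors.

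If $S$ is $k$-open, then $\omega\cap\CM_S=\emptyset$, so $S$ is $k$-open for $\omega\setminus\CM_S$. The latter event is independent of $\omega\cap\CM_S$. If it occurs and $\omega\cap\CM_S\ne\emptyset$, then $S$ is pivotal. It also has at most $k$ predecessors, since adding loops creates none. Summing over $S$ gives \eqref{eq:open}.

\emph{Step 2. An independent soup.} Fix a level $m\geq 2$. Consider the connected unions $W\supseteq\ol\D$ of level $m$ squares for which $\CC(W)$ is null. There is one on the event of Lemma~\ref{lem:circuit}. This class is closed under filling holes and, by (N1), under unions. Let $W_*$ be its largest element.

Fix a possible value $W$, and let $V$ be the component of its interior containing $\D$. It is simply connected, and $\D\subseteq V\subseteq4\D$. The event $\{W_*=W\}$ is determined by the variables $\lambda(\CC(W'))$ with $W'\supseteq W$, and these families do not depend on $\omega_V$. By (N4), the event is independent of $\omega_V$ and of the variables built from it. We condition on it.

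\emph{Step 3. Sequences of links.} Take $x,y\in\D$ at hyperbolic distance $r$. By Lemma~\ref{lem:gap}, fix $t$ and $\eta>0$ such that $\CG(x,y;t,\eta)$ is not null with probability at least $\tau(r)/2$. Fix $u<1$ such that the distance $r'$ between $ux$ and $uy$ is at least $r-1$. Constants below may depend on these choices, but not on $l$, $m$ or $W$.

Let $z$ be at distance $lr'$ from $0$ in the hyperbolic metric of $V$. Let $0=x_0,x_1,\dots,x_l=z$ be equally spaced on the geodesic, and put $\delta_i=\dist(x_i,\partial V)$. By Koebe's theorem, $\delta_i\ge ce^{-2lr'}$. We take $m$ so large, depending on $l$, that $2^{-m}$ is much smaller than this bound. Composing $\zeta\mapsto u\zeta$ with Riemann maps of $V$ gives conformal maps $\psi_i\colon\D\to U_i\Subset V$ with $\psi_i(x)=x_{i-1}$ and $\psi_i(y)=x_i$. Each $U_i$ lies within a constant hyperbolic distance $\varrho$ of $x_i$.

Let $G_z$ be the event that
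\begin{enumerate}[(a)]
\item for each $i$, the family $\CG(x,y;t,\eta)$ of the soup $\psi_i^{-1}(\omega_{U_i})$ is not null, and
\item some loop of $\omega_V$ meets $\D$ and surrounds the hyperbolic ball of radius $2\varrho+3$ about $0$.
\end{enumerate}
By conformal invariance and the Schwarz lemma, (b) has probability at least $c$. By (N4), $\p[G_z]\ge c(\tau(r)/2)^l$. Let $S=S(z)$ be the square containing $z$ with side in $[\delta_l,2\delta_l)$, and assume that this side is at most $10^{-3}$.

\emph{Step 4. On $G_z$, the square $S$ is $Cl^2$-open.} Let $\Lambda$ be a large constant. By Koebe's theorem, we may assume that $B(x_i,\Lambda\delta_i)$ contains $U_i$, and contains $10\ol B_S$ when $i=l$. Call $S'$ \emph{exceptional} if, for some $i$, the ball $B'=300B_{S'}$ meets $B(x_i,\Lambda\delta_i)$ and has diameter at least $\delta_i/\Lambda$. For each $i$ there are $O(l)$ possible levels and $O(1)$ such squares per level. So there are at most $Cl^2$ exceptional squares. We show that no other square precedes $S$.

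Let $S'$ be non-exceptional, and let $K\in\CC^{S'}$ have $10\ol B_S$ in its exterior. Its winding numbers about $0$ and $z$ differ. The loop in (b) is too large to belong to $\CM_{S'}$, so it lies inside $K$. Hence $K$ avoids the hyperbolic ball in (b).

If $K$ misses $B'$, let $\gamma_1=K$ and let $\gamma_2$ be constant. Otherwise $\ol{B'}$ misses both $0$ and $9B_S$, because it is small and meets $K$. Close up each excursion of $K$ outside $\ol{B'}$ by a path in $\ol{B'}$. Winding numbers add, so some excursion $\gamma_1$, closed up by $\gamma_2\subseteq\ol{B'}$, has different winding numbers about $0$ and $z$. In both cases $\gamma_1$ is free for $\omega$. It a.s.\ avoids the points $x_i$, and we choose $\gamma_2$ to avoid them too. Write $\gamma$ for the closed path.

We claim that $\gamma_1\not\subseteq U_i$ for every $i$. Suppose that $\gamma_1\subseteq U_i$. Since $S'$ is not exceptional, $\gamma$ then lies in the hyperbolic ball of radius $\varrho+1$ about $x_i$. This ball does not contain $0$, as $K$ avoids the ball in (b). So $\gamma$ does not wind about $0$. It does not wind about $z$ either, since it lies in $V$ and avoids $9B_S$, which contains $z$ and a point outside $V$. This contradiction proves the claim. Thus $\gamma_1$ is not contained in a filled cluster of $\omega_{U_i}$. As it cannot meet the boundary of one,
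\[ \gamma_1\cap U_i\subseteq\Upsilon^\circ(\omega_{U_i})\quad\text{for every }i. \]

For some $i$, the winding numbers of $\gamma$ about $x_{i-1}$ and $x_i$ differ. If $\gamma_2$ misses $\psi_i(t\ol\D)$, we may regard it as part of $\gamma_1$. If not, its preimage has diameter at most $\eta$, provided $\Lambda$ is large. So $K$ contains the image under $\psi_i$ of a member of the $i$th family in (a). By (N1) and (N2), the curves $K$ do not form a null family. That is, $S'$ does not precede $S$.

The same argument without $B'$ shows that the curves of $\CC$ with $10\ol B_S$ in their exterior are not null. Those with $10\ol B_S$ in their interior are not null either. Indeed, $10B_S$ contains a level $m$ square $Q\not\subseteq W$ which touches $W$, and (N1) would make $\CC(W\cup Q)$ null. Hence $S$ is $Cl^2$-open.

\emph{Step 5. Conclusion.} Choose $ce^{lr'}$ points $z$ at mutual hyperbolic distance at least $1$. By comparing areas, only boundedly many share a square $S(z)$, and only boundedly many have a square of side greater than $10^{-3}$. Sum over $W$ and use Lemma~\ref{lem:circuit} and \eqref{eq:open}. For large $l$ we get $c(e^{r'}\tau(r)/2)^l\le Cl^2$. Therefore $e^{r'}\tau(r)\le2$.
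\end{proof}

\subsection{Proof of non-degeneracy}
\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
\emph{Step 1. Circuits with few gaps.} Consider the soup in $\D$ and a closed hyperbolic ball $B_0$ centered at $0$. For a large integer $R$, cover the hyperbolic circle of radius $R$ by $O(e^R)$ closed unit hyperbolic balls $B_j$ with centers $y_j$ on it. Choose $t<1$ so that they lie in $t\D$. Call $B_j$ \emph{blocked} if the members of $\CG(0,y_j;t,0)$ which come from closed paths avoiding $B_0\cup B_j$ are not null.

If $B_j$ is blocked and each of $B_0,B_j$ is surrounded by a loop, then $0$ and $y_j$ are linked. By (N4), $\p[B_j\text{ blocked}]\le C(B_0)\tau(R)$. By Proposition~\ref{prop:tau} and Fatou's lemma, there is a.s.\ a finite $k$ such that at most $k$ balls are blocked for infinitely many $R$.

For such an $R$, choose one of the above closed paths for each ball which is not blocked, and let $K$ be the part of their union in $t\ol\D$. The possible sets $K$ lie in $\Upsilon^\circ$ and form a null family. The component containing $B_0$ of the complement of the paths and the blocked balls misses every $B_j$. Its outer boundary is a Jordan curve, because the paths and balls form a locally connected compact set. So $K$ and the blocked balls together contain a Jordan curve surrounding $B_0$.

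\emph{Step 2. Two points.} Now take the reference soup of $\D$. Let $x\ne y$ be measurably chosen points joined by a free arc $\gamma\subseteq\frac74\D$. We claim that the family $\CA$ of free paths in $2\D$ from $x$ to $y$ is null.

Fix a small $\eta$, and let $\eta'<\eta$ be given by Lemma~\ref{lem:free}(b) for both points. Choose a rational polygonal Jordan domain $U$ with $\gamma\subseteq U\subseteq\frac74\D$ which omits a point within $\eta'/2$ of each of $x$ and $y$. As $\gamma$ is free, it lies in one of the components $V$ in (S2). There are countably many pairs $(U,V)$, so Step 1 applies to $\varphi^{-1}(\omega_V)$, where $\varphi\colon\D\to V$ is a Riemann map. Take $B_0\supseteq\varphi^{-1}(\gamma)$. The sets $\varphi(K)$ form a null family by (N2). As $V$ has finite area, the diameters of the sets $\varphi(B_j)$ tend to $0$ uniformly as $R\to\infty$.

The image of the Jordan curve surrounds $x$ and $y$ and lies in $U$, so it passes within $\eta'/2$ of both. For large $R$, it contains an arc from $B(x,\eta')$ to $B(y,\eta')$ whose endpoints avoid the images of the blocked balls. The union of these images has at most $k$ components. For each in turn, delete the part of the arc between its first and last visits to a slight enlargement of the component. What remains lies in $\varphi(K)$ and has at most $k$ gaps. By (T3) in $V$, for large $R$ each gap can be filled by a free path of diameter at most $\eta$. By Lemma~\ref{lem:free}(b), two more such paths join the ends to $x$ and $y$. So (N3) gives $\lambda(\CA)\le(k+2)w(\eta)$.

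The number $k$ depends on $V$, and hence on $\eta$. But with $V$ fixed, we may let $R\to\infty$ and use an arbitrarily small diameter for the $k$ gaps. This improves the bound to $\lambda(\CA)\le2w(\eta)$. Letting $\eta\to0$ proves the claim.

\emph{Step 3. All pairs.} Let $\Delta_n$ be the supremum of the value of $\lambda_n$ on the free paths in $2\D$ from $x$ to $y$, over $x,y\in\ol\D$ joined by a free path in $\frac32\D$. Fix a small $\eta$. By Lemma~\ref{lem:free}(a), applied to a cover by small balls, there is a finite set $P$ such that every point of $\ol\D$ on a free path of diameter at least $\eta$ is joined to $P$ by a free path of diameter at most $\eta$. Step 2, applied to pairs in $P$, shows that the limit of $\Delta_n/a_n$ is at most $2w(\eta)$. So this limit is $0$.

Let $N<\infty$ be the number of path components of $Z\cap\frac32\D$ which contain a crossing of $\frac54\D\setminus\D$. The part in $\ol\D$ of an admissible path meets at most $N\vee1$ path components of $Z\cap\frac32\D$. Joining first and last visits to these in turn gives $Y_n(\D)\le(N\vee1)\Delta_n$. Hence $Y_n(\D)/a_n\to0$ in probability along a sequence of records, contradicting Lemma~\ref{lem:nonzero}.
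\end{proof}

\section{The resistance exponent}\label{sec:exp}

We now compare two resolutions. The point of the next lemma is that its constant does not grow with the number of scales between them.

\begin{lem}\label{lem:compare}
Let $\mathcal N$ be a set of integers along which $a_n/X_n(\D)$ is tight. There are $C,m_0$ such that the following holds. Let $n\in\mathcal N$, $m_0\le m\le n\wedge n'$ and $u>0$. Suppose that for at least $3\vartheta m$ levels $j\in[1,m]$,
\begin{equation}\label{eq:hyp}
n'-j\in\mathcal N\quad\text{and}\quad a_{n-i}\le u\,2^{-\theta(i-j)}a_{n'-j}\ \text{ for all }j\le i\le n.
\end{equation}
Then $a_n\le Cu\,a_{n'}$.
\end{lem}
\begin{proof}
Use the reference soup of $\D$, with $A=2\ol\D$. Apply Lemma~\ref{lem:good} to $W_S=Y_n(B_S)/a_{n-i}$ at the levels $i\le n$. Apply it also to the events $\{X_{n'}(B_S)\ge ca_{n'-j}\}$ at the levels satisfying \eqref{eq:hyp}, with $c$ small. With probability at least $1-C2^{-m}$, each $x\in A$ has at least $\vartheta m$ levels $j$ which satisfy \eqref{eq:hyp} and both conclusions. Let $\CS$ consist of the level $j$ squares containing $x$, over all such pairs $(x,j)$.

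Each $S\in\CS$ has a barrier $\rho_S$ at resolution $2^{-n'}$ with $\|\rho_S\|\le C/a_{n'-j}$. It is covered by the rings $\CR_j(x),\dots,\CR_n(x)$ and the ball $B(x,2L2^{-n})$. The sum of $Y_n$ over this ball and the active squares of these rings is at most
\[ C+C\sum_{i=j}^n2^{\theta(i-j)/2}a_{n-i}\le C_1u\,a_{n'-j}. \]

Suppose that a free crossing of $2\ol\D\setminus\D$ exists. Choose $\rho$ with $\|\rho\|\le1$ and $\ell_n^\rho\ge X_n(\D)/2$ on all such crossings. Put $e_S=C_1ua_{n'-j}\|\rho\one_{S^+}\|$. A free path with the same endpoints as a crossing contains a crossing. So by Lemma~\ref{lem:chain}, $\sum e_S\ge X_n(\D)/2$ for each cover of a crossing by squares of $\CS$. Also $\sum_{S\in\CS}e_S^2\|\rho_S\|^2\le Cu^2m$. Lemma~\ref{lem:layer} with $k=\lceil\vartheta m\rceil$ now gives $X_n(\D)\le CuX_{n'}(\D)$.

A crossing exists with some probability $p>0$. On this event, $X_{n'}(\D)\le Ca_{n'}$ outside probability $p/4$, by Lemmas~\ref{lem:dom} and~\ref{lem:chain} for a fixed cover by small squares. Also $X_n(\D)\ge a_n/C$ outside probability $p/4$. For large $m_0$, all of these events occur together with positive probability.
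\end{proof}

\begin{prop}\label{prop:exp}
There are $\alpha\ge2-d$ and a positive continuous function $b$, with $b(t\eps)/b(\eps)\to t^{-\alpha/2}$ as $\eps\to0$, such that under the reference law, for $\eps\in(0,1]$, the variables $b(\eps)/X_\eps(\D)$ are tight and the variables $Y_\eps(\D)/b(\eps)$ are bounded in $L^{q'}$ for every $q'<\infty$.
\end{prop}
\begin{proof}
\emph{Step 1. Records have bounded gaps.} Call $n$ a strong record if $a_{n-j}\le2^{-2\theta j}a_n$ for all $0\le j\le n$. The running maximum of $2^{-2\theta n}a_n$ eventually exceeds $2^{\theta n}$. It grows only at strong records, and by a factor at most $C_*$ each time. So $[0,n]$ contains at least $10\vartheta n-C$ strong records.

Apply Lemma~\ref{lem:compare} with $\mathcal N$ the set of records, $n$ a large record, $m=n$ and $n'=n+k$. If $n'-j$ is a strong record, then \eqref{eq:hyp} holds with $u=2^{-2\theta k}$. Hence $a_n\le C2^{-2\theta k}a_{n+k}$. Fix $k$ with $C2^{-\theta k}<1$. Then $(n,n+k]$ contains a record whenever $n$ is a large record. By (E3), $a_n/X_n(\D)$ is tight over all $n$, and $a_{n-j}\le C2^{-\theta j}a_n$ for all $0\le j\le n$.

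\emph{Step 2. Increments.} We may now take $\mathcal N$ to be all non-negative integers. Put $g(j)=\log_2(a_{n-j}/a_{n'-j})$. By Step 1, level $j$ satisfies \eqref{eq:hyp} as soon as $u\ge C2^{g(j)}$. Lemma~\ref{lem:compare}, also used with $n$ and $n'$ exchanged, gives a constant $C_2$ such that $|g(j)-g(0)|\le C_2$ for all but $6\vartheta m$ levels $j\in[1,m]$.

Let $k\ge m_0$ and $n,n'\ge3k$. Apply this with $m=2k$ to $(n,n')$ and to $(n-k,n'-k)$. Since $24\vartheta<1$, some $j\in(k,2k]$ has $g(j)$ within $C_2$ of both $g(0)$ and $g(k)$. So
\[ \big|\log_2(a_n/a_{n-k})-\log_2(a_{n'}/a_{n'-k})\big|\le C\quad\text{for }n,n'\ge3k, \]
and this is trivial for $k<m_0$. Average over $n'=3k,4k,\dots$. We find that $n^{-1}\log_2a_n$ has a limit $\alpha/2$, and that
\[ \big|\log_2(a_n/a_{n-k})-\alpha k/2\big|\le C\quad\text{for }n\ge3k. \]
Lemma~\ref{lem:growth} gives $\alpha\ge2-d$. Define $\log_2b(2^{-t})$ by interpolating $\log_2a_n$ linearly between $0$ and the integers $\lfloor(5/4)^l\rfloor$. Its slope tends to $\alpha/2$, and $b(2^{-n})\asymp a_n$. By (E3), the bounds for dyadic $\eps$ extend to all $\eps$.

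\emph{Step 3. Moments.} Given that a crossing exists, $X_n(\D)/a_n$ is tight in $(0,\infty)$. This holds for every admissible choice of $q$, so the normalizations for different $q$ are comparable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Cover $\ol{B(z,2r)}$ by finitely many small squares. If $\CA\ne\emptyset$, it contains a path in $\Upsilon^\circ$, and the upper bound follows from \eqref{eq:dich}, Lemmas~\ref{lem:dom} and~\ref{lem:chain}, and Proposition~\ref{prop:exp}. By (T2) and (E2), $\lambda_\eps(\CA)\ge c\min_SX_\eps(B_S)$. Since $X_\eps$ is increasing in the soup, Proposition~\ref{prop:exp} also gives the lower bound.
\end{proof}

\section{Existence of the CLE Brownian motion}\label{sec:form}

\subsection{Definition of the energy}
An \emph{Abel sequence} is a sequence $(\pi_k)$ of probability measures on $(0,1)$ in which $\pi_k$ is a finite convex combination of the measures $\beta\eps^{\beta-1}d\eps$ with $0<\beta\le1/k$. Its mass escapes to $0$. Under a fixed dilation, the density of $\pi_k$ with respect to $d\eps/\eps$ changes by a factor tending uniformly to $1$. Each $\pi_k$ is a mixture of the logarithmic averages over $[e^{-T},1]$, with $T\to\infty$ in probability. By Mazur's lemma, if $(G_\eps)$ is bounded in $L^2$ of a probability space, then $\int G_\eps\,d\pi_k$ converges a.s.\ for some Abel sequence.

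Fix such a sequence for $G_\eps=(Y_\eps(\D)/b(\eps))^2$ under the reference law. For a function $g$ of $\eps$ which is bounded on each $[\eps_0,\infty)$, set
\[ \langle g\rangle=\limsup_{k\to\infty}\Big(\int\frac{g(\eps)^2}{b(\eps)^2}\,d\pi_k(\eps)\Big)^{1/2}. \]
This is subadditive, it vanishes on bounded functions, and $\langle g(t\,\cdot)\rangle=t^{-\alpha/2}\langle g\rangle$.

The following definitions make sense for any relatively closed set $\Upsilon$ in a domain $D$. For $x,y\in\Upsilon$ and a compact $A\subseteq D$, let $\lambda_\eps(x,y;A)$ be the value of $\lambda_\eps$ on the paths in $\Upsilon\cap A$ from $x$ to $y$. Put
\[ h(x,y;A)=\langle\lambda_\cdot(x,y;A)\rangle, \]
with $h=\infty$ if there is no such path. A Radon measure $\sigma$ \emph{controls} $f\in C(\Upsilon)$ on an open set $O$ if
\begin{equation}\label{eq:control}
|f(x)-f(y)|^2\le h(x,y;A)^2\,\sigma(A)
\end{equation}
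whenever $A\subseteq O$ is compact and $h(x,y;A)<\infty$. Let $\Floc$ be the set of $f\in C(\Upsilon)$ which are controlled on a neighborhood of each point of $D$. It is an algebra, and it is stable under composition with Lipschitz functions.

To obtain a quadratic energy, we need a measure on $\Upsilon$ at each scale $s$. Let $m_s(E)$ be $s^{-2}$ times the integral over $u\in D$ of the probability that a planar Brownian motion from $u$ first hits $\Upsilon$ in $E$, and does so before leaving $B(u,s)\cap D$. Then $m_s(\ol{B(z,s)})\le4\pi$ for every $z$. On $\{x:\dist(x,\partial D)>3s\}$, define
\[ \mu_f^s(dx)=s^{-\alpha}\,m_s(dx)\int\one\big\{h(x,y;\ol{B(x,s)})<s^{\alpha/2}\big\}\,|f(x)-f(y)|^2\,m_s(dy). \]
If $\sigma$ controls $f$ on $O$ and $A^s\subseteq O$, then Fubini's theorem gives
\begin{equation}\label{eq:ub}
\mu^s_f(A)\le16\pi^2\sigma(A^s).
\end{equation}
We will choose a second deterministic Abel sequence $(\pi_k')$ and define
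\begin{equation}\label{eq:mu}
\mu_f=\lim_{k\to\infty}\int\mu_f^s\,d\pi_k'(s),
\end{equation}
where the limit is vague. By \eqref{eq:ub}, subsequential limits always exist.

\subsection{Conformal covariance}
\begin{lem}\label{lem:cov}
Let $\varphi\colon D\to\wt D$ be conformal and put $\wt f=f\circ\varphi^{-1}$. Then $f\in\Floc$ if and only if $\wt f$ is in the corresponding space for $\varphi(\Upsilon)$. If the limit \eqref{eq:mu} exists for $f$, then it exists for $\wt f$, and $\mu_{\wt f}=\varphi_*(|\varphi'|^{-\alpha}\mu_f)$.
\end{lem}
\begin{proof}
Suppose that $t\le|\varphi'|\le t'$ near a compact set $A$. For $K\subseteq A$ and small $\eps$, we have $\varphi(K)^{t\eps}\subseteq\varphi(K^\eps)$. Pulling back a weight $\rho$ to $(\rho\circ\varphi)|\varphi'|^2$ shows that $\lambda_{t\eps}(\varphi\CA)\le(t'/t)\lambda_\eps(\CA)$ for families in $A$. Hence
\[ \wt h(\varphi x,\varphi y;\varphi A)\le(t'/t)\,t^{\alpha/2}\,h(x,y;A). \]
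This and the same bound for $\varphi^{-1}$ prove the first claim.

Fix $z$ and $\delta>0$, and put $t=|\varphi'(z)|$ and $\wt s=e^\delta ts$. On a small neighborhood of $z$ and for small $s$, we have $\varphi(B(u,s))\subseteq B(\varphi(u),\wt s)$. Conformal invariance of planar Brownian motion gives $\varphi_*m_s\le e^{C\delta}\wt m_{\wt s}$ there. By the display, a pair which satisfies the indicator at scale $s$ is mapped to a pair which satisfies it at scale $\wt s$. Thus $\varphi_*\mu_f^s\le e^{C\delta}t^\alpha\mu^{\wt s}_{\wt f}$ near $\varphi(z)$. The analogous bound holds for $\varphi^{-1}$. Integrate against $\pi_k'$, use its asymptotic dilation invariance, and let $\delta\to0$.
\end{proof}

It therefore suffices to study the $\CLE_\kappa$ carpet in $D=\D$, which we do from now on. Every small square which meets $\Upsilon$ in a given compact set is active, since $\Upsilon^\circ$ is path-connected and dense in $\Upsilon$.

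\subsection{Continuity and test functions}
Put $H(B)=\langle Y_\cdot(B)\rangle$. This variable is local. If $B$ has radius $r$, the reference law of $r^{-\alpha/2}H(B)$ does not depend on $B$. It has all moments, by Proposition~\ref{prop:exp}, the choice of $(\pi_k)$ and Fatou's lemma. By Lemma~\ref{lem:dom} and the Borel--Cantelli lemma, a.s.
\begin{equation}\label{eq:H}
H(B_S)\le2^{-j(\alpha/2-o(1))}\quad\text{for active $S$ of level }j\to\infty,
\end{equation}
locally uniformly. Suppose that a path in $\Upsilon$ from $x$ to $y$ is covered by finitely many balls $B_i$ with $2\ol B_i\subseteq\D$. By (T2) and (T3), it can be replaced by a free path and two paths of diameter at most $\eps$. Lemma~\ref{lem:chain} then gives
\begin{equation}\label{eq:hH}
h\Big(x,y;\bigcup_i2\ol B_i\Big)\le\sum_iH(B_i).
\end{equation}
In particular, for each fixed small $\eta$, locally uniformly as $y\to x$,
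\begin{equation}\label{eq:holder}
h(x,y;\ol{B(x,\eta)})\le\dpath(x,y)^{\alpha/2-o(1)}.
\end{equation}
By (T3), $\dpath$ induces the Euclidean topology. So functions controlled by measures of bounded mass are locally equicontinuous.

\begin{lem}\label{lem:barriers}
For each $\vartheta'>0$ there is $C$ such that a.s., for each compact $A$ and all large $n$, there is $G_n\subseteq(0,1)$ with $\limsup_k\pi_k(G_n)>1/2$ and the following property. For $\eps\in G_n$ and $x\in A$, for all but $\vartheta'n$ levels $j\le n$, there is a barrier at $(x,j)$ at resolution $\eps$ with norm at most $C2^{\alpha j/2}/b(\eps)$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:good} to the events $\{X_\eps(B_S)\ge cb(2^j\eps)\}$ at the levels $j\le n$. For $\eps$ small in terms of $n$, we have $b(2^j\eps)\ge\frac122^{-\alpha j/2}b(\eps)$. So for each such $\eps$, the property fails with probability at most $C2^{-n}$. Let $G_n$ be the set where it holds. Fatou's lemma gives $\E[\liminf_k\pi_k(G_n^c)]\le C2^{-n}$, and the Borel--Cantelli lemma applies.
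\end{proof}

\begin{lem}\label{lem:bump}
Almost surely, for each compact $A$, each $\delta>0$, all small $r$ and all $x\in\Upsilon\cap A$, there is $f\in C(\Upsilon)$ which is controlled on $\D$ by a measure of mass at most $r^{-\alpha-\delta}$, equals $1$ at $x$, and vanishes at each point not joined to $x$ by a path in $\Upsilon\cap B(x,r)$.
\end{lem}
\begin{proof}
Take $\vartheta'$ small, and let $n$ be least with $4L2^{-(1-2\vartheta')n}<r$. For $\eps\in G_n$, choose a barrier $\rho_\eps$ at $(x,j)$ with $(1-2\vartheta')n\le j\le n$ and $b(\eps)^2\|\rho_\eps\|^2\le C2^{\alpha n}$. Put
\[ f_\eps(y)=\Big(1-\inf_\gamma\ell^{\rho_\eps}_\eps(\gamma)\Big)_+, \]
where $\gamma$ ranges over the paths in $\Upsilon$ from $x$ to $y$. It vanishes where required, and $f_\eps(x)\to1$ as $\eps\to0$. For each compact $A'$,
\[ |f_\eps(y)-f_\eps(y')|\le\lambda_\eps(y,y';A')\,\|\rho_\eps\one_{(A')^\eps}\|. \]

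Along a subsequence with $\pi_k(G_n)\ge1/2$, let $f^k$ and $\sigma^k$ be the averages of $f_\eps$ and $b(\eps)^2\rho_\eps^2\,dz$ under $\pi_k(\cdot\mid G_n)$. Pass to a further subsequence along which $\sigma^k\to\sigma$ and $f^k$ converges on a countable dense set. By Cauchy--Schwarz,
\[ \limsup_k|f^k(y)-f^k(y')|^2\le2h(y,y';A')^2\sigma(A'). \]
By \eqref{eq:holder}, $f^k$ converges everywhere to a continuous function controlled by $2\sigma$. The mass of $\sigma$ is at most $Cr^{-\alpha/(1-2\vartheta')}$.
\end{proof}

Let $\CF_c$ be the compactly supported part of $\Floc$. By Lemma~\ref{lem:bump}, it separates points and contains a function equal to $1$ on any given compact subset of $\Upsilon$.

\subsection{The energy controls the function}
We now prove a converse to \eqref{eq:ub}.

\begin{prop}\label{prop:key}
There is a deterministic $C$ such that a.s.\ the following holds. If $f\in\Floc$, and $\mu$ is a subsequential limit in \eqref{eq:mu} for any Abel sequence, then $C\mu$ controls $f$ on $\D$.
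\end{prop}

For a closed set $E$ inside an open set $E'$, let $v_f(E,E')$ be the sum, over the path components $P$ of $\Upsilon^\circ\cap E'$, of the oscillation of $f$ on $P\cap E$. We use it only for small squares and balls, where finitely many components meet $E$ by Lemma~\ref{lem:free}(a). If a path in $\Upsilon^\circ$ from $x$ to $y$ is covered by $E_1,\dots,E_k$, then
\begin{equation}\label{eq:osc}
|f(x)-f(y)|\le\sum_iv_f(E_i,E_i').
\end{equation}
Indeed, the sets of times spent in the various $P\cap E_i$ form a finite closed cover of the time interval. So its ends are joined by a sequence of distinct such sets, each meeting the next.

\begin{lem}\label{lem:regular}
For each $\eta>0$ there are $K,K'$ such that a.s., for each compact $A$, all large $n$ and all $x\in A$, all but $4\vartheta n$ levels $j\le n$ have the following property. The level $j$ square $S$ containing $x$ has a finite cover by sets $E_i\subseteq E_i'\subseteq S^+$ such that
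\begin{equation}\label{eq:regular}
\Big(\sum_iv_f(E_i,E_i')\Big)^2\le2^{-\alpha j}\big(K'\mu^s_f(S^+)+\eta\,\sigma(S^+)\big)
\end{equation}
whenever $\sigma$ controls $f$ on $S^+$ and $s\in[K2^{-j},2K2^{-j}]$.
\end{lem}
\begin{proof}
\emph{Step 1. One square.} Let $Q$ be a square of side $r$. Its \emph{classes} are the path components of $Z\cap3B_Q$ which contain a crossing of $2B_Q\setminus B_Q$. Let $N_Q<\infty$ be their number. Call $Q$ \emph{$(\eta',\Lambda)$-tame} if
\begin{itemize}
\item $N_Q\le\Lambda$ and $H(4B_Q)\le\Lambda r^{\alpha/2}$, and
\item each $y\in Q$ in a class lies in a ball $B_y\subseteq2B_Q$ with $N_QH(B_y)\le\eta'r^{\alpha/2}$, and the path component of $y$ in $Z\cap B_y$ contains a Jordan curve enclosing area at least $r^2/\Lambda$.
\end{itemize}
This event is local, and for fixed $\eta'$ its reference probability tends to $1$ as $\Lambda\to\infty$. Indeed, $H(4B_Q)$ is a.s.\ finite, because the reference law of $Z\cap10B_Q$ for $B_Q$ is absolutely continuous with respect to that for $4B_Q$. By \eqref{eq:H}, which holds for the reference soup too, we can take the $B_y$ to be the balls of the squares of one sufficiently high level. By Lemma~\ref{lem:free}, only finitely many components then occur, and each contains a Jordan curve.

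Suppose that $Q$ is tame and $y\in Q\cap\Upsilon^\circ$. Let $F_y$ be the part of $\Upsilon$ on or inside the curve attached to $y$. Its points are joined to $y$ in $\Upsilon\cap B_y$. By \eqref{eq:hH}, $|f-f(y)|\le H(B_y)\sigma(4\ol B_Q)^{1/2}$ on $F_y$. Also $m_s(F_y)\ge r^2/(\Lambda s^2)$ for $s\ge8r$. If $y,y'$ are in the same class and $s/r$ is large in terms of $\Lambda$, then \eqref{eq:hH} for $4B_Q$ shows that all pairs in $F_y\times F_{y'}$ satisfy the indicator in $\mu_f^s$. Averaging over these pairs and summing over the classes gives
\begin{equation}\label{eq:tame}
v_f(Q,3B_Q)\le\frac{\Lambda^2s^2}{r^2}\big(s^\alpha\mu_f^s(4B_Q)\big)^{1/2}+2\eta'\big(r^\alpha\sigma(4\ol B_Q)\big)^{1/2}.
\end{equation}

\emph{Step 2. Choice of levels.} Let $t\ge4$. Apply Lemma~\ref{lem:good} three times. For large $n$, all but $4\vartheta n$ levels $j\le n$ satisfy the following for active squares $Q$:
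\begin{enumerate}[(a)]
\item $H(B_Q)\le C2^{-\alpha i/2}2^{\theta(i-j)/2}$ for $Q\in\CR_i(x)$ and $i\ge j$;
\item $N_Q\le C$ for $Q\in\CR_{j+t-3}(x)$;
\item $Q$ is $(\eta',\Lambda)$-tame for $Q\in\CR_j(x)\cup\dots\cup\CR_{j+t}(x)$.
\end{enumerate}
Here $\Lambda$ depends on $t$ and $\eta'$, but $C$ does not.

Cover $S$ by the squares of the rings in (c) and by $I=\ol{B(x,2L2^{-j-t})}$. Put $I'=B(x,32L2^{-j-t})$. Each path component of $\Upsilon^\circ\cap I'$ which meets $I$ contains a class of a square in (b). So there are at most $C$ such components. A path in $I'$ is covered by the rings of levels $j+t-4,\dots,i$ and a bounded number of further level $i$ squares. Apply \eqref{eq:hH} and (a), and let $i\to\infty$ using \eqref{eq:H}. Since $\alpha/2\ge4\theta$, we get
\[ v_f(I,I')\le C2^{-\theta t}2^{-\alpha j/2}\sigma(S^+)^{1/2}. \]
Inactive squares contribute nothing. Adding \eqref{eq:tame} over the active squares in (c), the total coefficient of $2^{-\alpha j/2}\sigma(S^+)^{1/2}$ is at most $C(2^{-\theta t}+\eta')$. Choose $t$ and $\eta'$ to make this at most $\sqrt{\eta/2}$. Then choose $\Lambda$, $K$ and $K'$, in this order.
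\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Fix $O\Subset\D$. Summing finitely many local controls gives a finite measure $\sigma$ which satisfies \eqref{eq:control} for all sufficiently small compact subsets of $O$. We show that, for any such $\sigma$, the measure $C_1\mu+\sigma/2$ controls $f$ on $O$, where $C_1$ is deterministic. Iterating then shows that $2C_1\mu$ controls $f$ on $O$.

Let $A\subseteq O$ be compact, let $x\ne y$, and let $h'$ be finite with $h'>h(x,y;A)$. Fix $\delta$ with $A^\delta\subseteq O$, and take $n$ large. By Chebyshev's inequality, $\lambda_\eps(x,y;A)\le2h'b(\eps)$ with $\pi_k$-probability at least $3/4$ for large $k$. So some $\eps$ with this property lies in the set $G_n$ of Lemma~\ref{lem:barriers}, where we take $\vartheta'=\vartheta$.

Each point of $A^{\delta/2}$ has at least $n/2$ levels in $[\vartheta n,n]$ which satisfy both Lemma~\ref{lem:barriers} and Lemma~\ref{lem:regular}. Let $\CS$ be the set of the corresponding squares. Let $\rho_S$ be their barriers, and let $e_S$ be the sum in \eqref{eq:regular}. Let $\rho$ be given by Lemma~\ref{lem:layer} with $k=\lceil n/2\rceil$. By \eqref{eq:osc}, (T2) and upper semicontinuity, $\ell^\rho_\eps(\gamma)\ge|f(x)-f(y)|$ for every path $\gamma$ in $\Upsilon\cap A$ from $x$ to $y$. Hence $|f(x)-f(y)|\le2h'b(\eps)\|\rho\|$.

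Average \eqref{eq:regular} over $s$, and use the bounded overlap of the balls $S^+$ at each level. This gives
\[ b(\eps)^2\|\rho\|^2\le\frac Cn\sum_{S\in\CS}2^{\alpha j(S)}e_S^2\le\frac{CK'}n\int_{2^{-n}}^1\mu_f^s(A^\delta)\frac{ds}s+C\eta\,\sigma(A^\delta), \]
where $j(S)$ is the level of $S$ and $C$ does not depend on $\eta$. Fix $\eta$ with $4C\eta\le1/2$. The measures in an Abel sequence are mixtures of logarithmic averages, so the lower limit of the first term as $n\to\infty$ is at most $CK'\mu(A^\delta)$. Finally let $\delta\to0$ and $h'\downarrow h(x,y;A)$.
\end{proof}

\begin{lem}\label{lem:limit}
There is a deterministic Abel sequence $(\pi_k')$ such that a.s.\ the limit \eqref{eq:mu} exists for every $f\in\Floc$.
\end{lem}
\begin{proof}
Let $\mathcal K_l$ be the set of $f\in C(\Upsilon)$ which vanish outside $(1-1/l)\D$ and are controlled on $\D$ by a measure of mass at most $1$. It is convex and symmetric. It is compact for the uniform norm, by \eqref{eq:holder}, the connectedness of $\Upsilon$, and vague compactness of measures. So it is the unit ball of a Banach space $\mathcal B_l$.

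Take the limit of the total masses in \eqref{eq:mu} along an ultrafilter, for any Abel sequence. By \eqref{eq:ub} and Proposition~\ref{prop:key}, the result is the square of an equivalent Hilbert norm on $\mathcal B_l$. Hence $\mathcal K_l$ is weakly compact. Point evaluations are continuous on $\mathcal B_l$, so the weak, pointwise and uniform topologies agree on $\mathcal K_l$. A uniformly dense sequence in $\mathcal K_l$ therefore spans a norm-dense subspace of $\mathcal B_l$.

By \eqref{eq:holder}, it suffices to check \eqref{eq:control} for $x,y$ in a countable dense set and $A$ a finite union of squares. So $\mathcal K_l$ is a measurable random compact set, and a dense sequence in it can be selected measurably. Consider the variables $\int\phi\,d\mu_f^s$, where $f$ is a rational linear combination of the selected functions and $\phi$ runs over a countable dense set of test functions. There are countably many, and by \eqref{eq:ub} each is bounded in $s$ by a finite constant. Normalize them, and apply Mazur's lemma on the product of the probability space with this countable set. We get an Abel sequence along which all of them converge a.s.

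By \eqref{eq:ub} and density, the convergence extends to each $\mathcal B_l$. Every element of $\CF_c$ lies in some $\mathcal B_l$, by Proposition~\ref{prop:key}. Every $f\in\Floc$ agrees on any given compact set with an element of $\CF_c$.
\end{proof}

\subsection{Proof of the main theorem}
We use the volume estimates of \cite[Section~1.2]{MY2}. With the Borel--Cantelli lemma, they give that a.s., locally uniformly in $x\in\Upsilon$ as $r\to0$,
\begin{equation}\label{eq:vol}
\Xi(B(x,r))=r^{d+o(1)},\qquad\Xi(\{y:\dpath(x,y)\le r\})=r^{d+o(1)}.
\end{equation}
In particular, $\Xi$ has full support in $\Upsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\Floc$ and $\mu_f$ by \eqref{eq:control} and \eqref{eq:mu}, using the same two Abel sequences in every domain. Lemmas~\ref{lem:cov} and~\ref{lem:limit} show that $\mu_f$ is well defined and that Definition~\ref{def:energy}(ii) holds. It is quadratic in $f$ because $\mu_f^s$ is. Part (iii) holds because $h(\cdot,\cdot;A)$ depends only on $\Upsilon\cap A$, and $\mu_f^s$ at a point depends only on the data within distance $3s$.

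We check (i). By conformal covariance we may work in $\D$, with $\mu_f$ and $\Xi$ multiplied by positive continuous weights. Proposition~\ref{prop:key}, \eqref{eq:holder} and the full support of $\Xi$ give, for each compact $A$,
\begin{equation}\label{eq:sup}
\sup_{\Upsilon\cap A}f^2\le C_A\big(\CE(f)+\|f\|_{L^2(\Xi)}^2\big)\quad\text{for }f\in\CF_c.
\end{equation}
Let $(f_n)\subseteq\CF_c$ be Cauchy for the norm on the right. It converges locally uniformly to some $f$. The function $f-f_n$ is controlled by any vague limit point of $C\mu_{f_m-f_n}$ as $m\to\infty$. So $f\in\Floc$, and \eqref{eq:ub} gives $\CE(f-f_n)\le C\limsup_m\CE(f_m-f_n)\to0$. Thus $\CE$ is closable, $\CF\subseteq\Floc$, and $\CE$ is given on $\CF$ by the same formula.

Normal contractions decrease $\mu_f^s$, so the closure is a Dirichlet form. It is regular by Lemma~\ref{lem:bump} and the Stone--Weierstrass theorem. If $g$ has compact support and $f$ is constant near that support, the bilinear version of $\mu^s$ vanishes on $(f,g)$ for small $s$. So the form is strongly local. Points have positive capacity by \eqref{eq:sup}. If $I$ is an invariant set, then $\one_If\in\CF$ for all $f\in\CF_c$, so $\one_I$ has a continuous version. As $\Upsilon$ is connected, $I$ is trivial. This proves (i).

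The upper bound on $R(x,y)$ follows from Proposition~\ref{prop:key} and \eqref{eq:holder}. The lower bound follows from \eqref{eq:ub} and Lemma~\ref{lem:bump} with $r=\dpath(x,y)/3$.

Finally, let $g$ be the Green's function of the diffusion killed upon leaving $B(x,r)$. It is the reproducing kernel of $\CE$ on the functions which vanish outside this ball, and $T(x,r)=\int g(x,y)\,d\Xi(y)$; see \cite{FOT,Ki1}. The two bounds just used give $g(x,x)=r^{\alpha+o(1)}$. By the contraction property, $0\le g(x,y)\le g(x,x)$, so \eqref{eq:vol} gives $T(x,r)\le r^{d+\alpha+o(1)}$. Moreover,
\[ |g(x,x)-g(x,y)|^2\le R(x,y)\,g(x,x). \]
For each $\delta>0$ and small $r$, it follows that $g(x,y)\ge g(x,x)/2$ when $\dpath(x,y)\le r^{1+\delta}$. The lower bound on $T(x,r)$ now follows from \eqref{eq:vol}.
\end{proof}

\end{document}
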